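\documentclass[a4paper]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width={16cm},left=2.5cm,bottom=3cm,top=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\Ds}{\mathcal D^{s,2}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}

\title[Strong unique continuation for stable operators]
{Strong unique continuation for stable operators: generic validity and critical rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it 2020 Mathematics Subject Classification:} 35B60, 35R11, 47G20, 35C20.\\
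\indent{\it Keywords:} Stable operators; unique continuation; Carleman inequalities; Hardy potentials.}

\begin{abstract}
We study strong unique continuation for $Lu=hu$, where $L$ is an anisotropic stable operator of order $2s$ in $\R^N$ and no extension problem is available. For all $N\geq2$ and $s\in(0,1)$, we prove that it holds with every potential in $L^p_{\rm loc}$, $p>N/(2s)$, for an explicit dense family of kernels, and then for a residual set of smooth kernels. For critical potentials we obtain a classification: an operator with analytic kernel has strong unique continuation with Hardy potentials if and only if it is the fractional Laplacian up to a linear change of variables.
\end{abstract}

\maketitle

\section{Introduction and main results}

Fix $N\geq2$ and $s\in(0,1)$. This paper concerns the equation
\begin{equation}\label{eq}
Lu=hu\qquad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^N$ is open and $L$ is a symmetric stable operator,
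\[
Lu(x)=\mathrm{P.V.}\int_{\R^N}\big(u(x)-u(x+y)\big)\frac{a(y/|y|)}{|y|^{N+2s}}\,dy .
\]
We call $u$ \emph{flat} at $x_0$ if $\int_{B_r(x_0)}u^2\,dx=O(r^k)$ as $r\to0^+$ for every $k$. \emph{Strong unique continuation} means that a solution which is flat at one point of $\Omega$ vanishes in $\R^N$.

When $a$ is constant, $L$ is a multiple of $(-\Delta)^s$ and the problem is well understood. Fall and Felli \cite{FF} obtained local asymptotics and strong unique continuation from a monotonicity formula for the Caffarelli--Silvestre extension \cite{CS}. R\"uland \cite{Ru} treated rough potentials by Carleman estimates for the same extension; see \cite{Yu,GFR} for variable coefficients and higher orders. De Luca, Felli and Vita carried the monotonicity method to $C^{1,1}$ and conical boundary points \cite{DFV,DFV2}. Recently Prasad \cite{Pr} reached the critical class $h\in L^{N/(2s)}_{\rm loc}$ for $N\geq3$, using the estimates of Jerison, Kenig and Stein \cite{JK} for the Riesz kernel.

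All of these results concern powers of second order differential operators. Regularity theory, by contrast, is available for general stable operators \cite{RS}, so one would like to know which of them have unique continuation. The literature on this question deals with \emph{antilocality}, the property that $u=Lu=0$ in an open set forces $u\equiv0$. We refer to \cite{Li,GSU} for powers of elliptic operators, to \cite{Is,CGR} for directional versions, to \cite{BS} for a criterion and counterexamples among L\'evy operators, and to \cite{Lin} for polynomial $a$. We know of no strong unique continuation theorem with bounded potentials for a stable operator in dimension $N\geq2$ that is not a linear image of $(-\Delta)^s$. The local theory gives reason for doubt: Alinhac \cite{Al} showed that strong unique continuation fails, for suitable lower order terms, as soon as a differential operator has two simple complex characteristics which are not conjugate.

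We show that the answer depends on the strength of the potential. Below the critical scale, strong unique continuation holds for a generic stable operator. At the critical scale, it singles out the fractional Laplacian among operators with analytic kernels.

Let $\mathcal A$ be the set of even, strictly positive $a\in C^\infty(\Sp)$. With the $C^\infty$ topology it is a Baire space. For $a\in\mathcal A$ the symbol
\[
m(\xi)=\int_{\R^N}\big(1-\cos(\xi\cdot y)\big)\frac{a(y/|y|)}{|y|^{N+2s}}\,dy
\]
is even, homogeneous of degree $2s$, and comparable to $|\xi|^{2s}$. Let $\Ds$ be the completion of $C_c^\infty(\R^N)$ in the norm $\||\xi|^s\widehat u\|_{L^2}$. A \emph{solution} of \eqref{eq} is a function $u\in\Ds$ such that
\[
\int_{\R^N}m\,\widehat u\,\overline{\widehat\varphi}\,d\xi=\int_\Omega hu\varphi\,dx\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\]
Solutions and potentials are real valued. We denote by $\mathcal U$ the set of $a\in\mathcal A$ for which strong unique continuation holds for every open set $\Omega$ and every potential
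\begin{equation}\label{sub}
h\in L^p_{\rm loc}(\Omega)\quad\text{with}\quad p>p_0:=\frac N{2s}.
\end{equation}

We say that $L$, or $a$, is of \emph{finite type} if
\begin{equation}\label{type}
m(\xi)=\frac{Q(\xi)^{s+j}}{P(\xi)}
\end{equation}
for an integer $j\geq0$, a positive definite quadratic form $Q$, and a homogeneous polynomial $P$ of degree $2j$. The least such $j$ is the \emph{type} of $L$. The operators of type $0$ are $(-\operatorname{div}A\nabla)^s$ with $A$ constant. The symbol $|\xi|^{2s+2}/(A\xi\cdot\xi)$, with $A$ symmetric, close to the identity and not scalar, gives an operator of type $1$.

\begin{Theorem}\label{t:type}
Let $a\in\mathcal A$ be of finite type and let $h$ satisfy \eqref{sub}. If a solution of \eqref{eq} is flat at a point of $\Omega$, then it vanishes in $\R^N$.
\end{Theorem}

Kernels of finite type are dense, and this leads to our main positive result.

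\begin{Theorem}\label{t:generic}
The set $\mathcal U$ is a dense $G_\delta$ subset of $\mathcal A$.
\end{Theorem}

The residual set does not depend on the potential, the domain or the point. For these operators we also obtain local asymptotics.

\begin{Corollary}\label{c:asym}
Let $a\in\mathcal U$, let $h$ satisfy \eqref{sub}, and let $u\not\equiv0$ solve \eqref{eq}. For every $x_0\in\Omega$ there are $k\in\N$, $\delta>0$ and a homogeneous polynomial $q\not\equiv0$ of degree $k$ such that
\[
u(x_0+x)=q(x)+O(|x|^{k+\delta})\qquad\text{as }x\to0 .
\]
The set $\{u=0\}\cap\Omega$ is covered by countably many Lipschitz hypersurfaces. In particular it has measure zero.
\end{Corollary}

The last property is the form of unique continuation used in inverse problems with one measurement \cite{GRSU} and in the strict monotonicity of eigenvalues \cite{FI}.

\begin{remark}
The set $\mathcal U$ is not all of $\mathcal A$, by the mechanism of the examples in \cite{BS}. If the kernel of $L$ equals $|y_N|^{-N-2s}$ in a double cone around $e_N$ and $\phi$ is a bump function concentrated near $e_N$, then $u=\partial_1\phi$ satisfies $u=Lu=0$ near $0$.
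\end{remark}

Our last result classifies the analytic kernels for which critical potentials are allowed.

\begin{Theorem}\label{t:rigid}
Let $a\in\mathcal A$ be real analytic and $\Omega=B_1$.
\begin{itemize}
\item[\rm(i)] If $L$ has type $0$ and $|x|^{2s}h\in L^\infty(B_1)$, every solution which is flat at $0$ vanishes in $\R^N$.
\item[\rm(ii)] For every other $L$ there are a potential $h$, with $|x|^{2s}h$ bounded and tending to $0$ as $x\to0$, and a continuous solution $u\not\equiv0$ such that $u(x)=O(|x|^k)$ for all $k$. Unless $L$ has type $1$, one can require in addition that $h\in L^{N/(2s)}(B_1)$.
\end{itemize}
\end{Theorem}

Part (i) is included to complete the equivalence, and we claim no novelty for it; compare \cite{FF,Ru,GFR}. Kernels of finite type are analytic, so part (ii) shows that the range of $p$ in Theorem \ref{t:type} is sharp for every type $j\geq2$. It also shows that the theorem of \cite{Pr} fails for every analytic kernel outside types $0$ and $1$. We do not know whether (ii) holds for all smooth kernels, and we do not treat boundary points.

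We now describe the proofs. For an operator of type $j\geq1$, the Mellin transform approach of \cite{JK} gives a Carleman inequality whose constant grows like a power of the parameter. This is too weak to absorb a potential on a fixed ball, but it does limit the growth of the weighted norms of a flat solution. Nonlocality supplies a second piece of information: the Mellin transform of a flat solution vanishes along an arithmetic progression which starts next to the characteristic set. For suitable values of the parameter, Jensen's formula then shows that the solution has almost no mass near that set, and an elliptic estimate ends the proof. The idea of choosing the Carleman parameter according to the solution is due to Wolff \cite{Wo}. Genericity follows because limits of flat solutions are flat.

For Theorem \ref{t:rigid} we raise the order of vanishing one step at a time on separated scales, as in the constructions of Meshkov \cite{Me}. Each step requires a source which is pointwise much smaller than the Taylor remainder of its own potential. We call such a source a resonance. The main difficulty is to find resonances of \emph{every} large order for a kernel about which nothing explicit is known. We prove that their absence along a mere subsequence forces $L$ to be of finite type. For types $j\geq1$ we construct them directly.

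Section \ref{s:setting} contains preliminary material. Theorem \ref{t:type} and Theorem \ref{t:rigid}(i) are proved in Section \ref{s:type}, Theorem \ref{t:generic} and Corollary \ref{c:asym} in Section \ref{s:generic}, and Theorem \ref{t:rigid}(ii) in Section \ref{s:critical}. The explicit resonances are computed in Appendix \ref{s:app}.

\section{Functional setting and the fundamental solution}\label{s:setting}

We write $d=N-2s>0$, $r=|x|$ and $D=-i\nabla$.

\subsection{The fundamental solution}
The operator $m(D)^{-1}$ is convolution with an even function $G$, homogeneous of degree $-d$. This function is strictly positive, being the Green function of a transient symmetric stable process. We write $Gf=G*f$.

\begin{Lemma}\label{l:G}
The function $G|_{\Sp}$ is smooth, depends continuously on $a\in\mathcal A$ in the $C^\infty$ topology, and is analytic if and only if $a$ is. Formula \eqref{type} holds if and only if $G=\widetilde P/\widetilde Q^{\,j+d/2}$, where $\widetilde Q$ is the form dual to $Q$ and $\widetilde P$ is a homogeneous polynomial of degree $2j$. Kernels of finite type are dense in $\mathcal A$.
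\end{Lemma}
\begin{proof}
Let $Y$ be a spherical harmonic of even degree $\ell$ and let $z=\pm2s$. By Bochner's formula \cite[Chapter IV]{SW}, continued analytically in $z$, the Fourier transform of $|x|^{-N-z}Y(x/|x|)$ is
\[
c_{N,z}(-1)^{\ell/2}\,\frac{\Gamma(\frac{\ell-z}2)}{\Gamma(\frac{\ell+N+z}2)}\,|\xi|^zY(\xi/|\xi|).
\]
The coefficients are nonzero and comparable in modulus to a power of $1+\ell$. Hence $a\mapsto m$ and $1/m\mapsto G$ are given by automorphisms of the space of even smooth functions on $\Sp$. These maps and their inverses preserve analytic functions and polynomials of degree at most $2j$. This gives the first assertion and, after a linear change of variables making $Q=|\xi|^2$, the second. For the third, approximate $1/m$ in $C^\infty(\Sp)$ by even polynomials. The corresponding kernels converge to $a$, so they are eventually positive.
\end{proof}

We introduce the Taylor terms of $x\mapsto G(y-x)$,
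\[
H_i(x,y)=\frac{(-x\cdot\nabla)^iG(y)}{i!},\qquad S_k=\sum_{i=0}^kH_i,
\]
and use the same letters for the integral operators with these kernels. We set $T_kf=Gf-S_kf$. Since $y\cdot\nabla_yH_i=-(d+i)H_i$ and $-x\cdot\nabla_yH_i=(i+1)H_{i+1}$, we have
\begin{equation}\label{tele}
\big((y-x)\cdot\nabla_y+d\big)S_k=(k+1)H_{k+1}.
\end{equation}

\subsection{The Mellin transform}
We identify $\R^N\setminus\{0\}$ with the cylinder $\mathcal C=\R\times\Sp$ through $(\log r,x/r)$. The measure on $\mathcal C$ is $r^{-N}dx$. Let $v_\ell(r)$ be the projection of $v(r\,\cdot)$ on spherical harmonics of degree $\ell$, and denote the $L^2(\Sp)$ norm by $|\cdot|$. For $\tau\geq1$ put
\[
\widetilde v_\ell(z)=\int_0^\infty r^{-z}v_\ell(r)\frac{dr}r,\qquad
\|v\|_{\tau,\alpha}^2=\frac1{2\pi}\sum_\ell\int_\R\Lambda^{2\alpha}|\widetilde v_\ell(\tau+it)|^2dt,\qquad \Lambda=\tau+\ell+|t|.
\]
Thus $\|v\|_{\tau,0}=\|r^{-\tau}v\|_{L^2(\mathcal C)}$. The Sobolev inequality on $\mathcal C$ and its dual give, uniformly in $\tau$,
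\begin{equation}\label{sob}
\|r^{-\tau}v\|_{L^{2N/(N-2s)}(\mathcal C)}\leq C\|v\|_{\tau,s},\qquad
\|v\|_{\tau,-s}\leq C\|r^{-\tau}v\|_{L^{2N/(N+2s)}(\mathcal C)} .
\end{equation}
The operator $r^{2\sigma}(-\Delta)^\sigma$ acts on $\widetilde v_\ell$ as multiplication by
\begin{equation}\label{mu}
\mu_\ell(z)=4^\sigma\,\frac{\Gamma(\frac{\ell-z}2+\sigma)}{\Gamma(\frac{\ell-z}2)}\,
\frac{\Gamma(\frac{\ell+z+N}2)}{\Gamma(\frac{\ell+z+N}2-\sigma)} .
\end{equation}
For $\sigma=s$ and $v\in\Ds$ this holds on the line $\Re z=-d/2$, see \cite{Ya}. The case $\sigma=s+j$ follows by applying the differential operator $(-\Delta)^j$. For $\sigma=s$ the multiplier on that line is positive and comparable to $(1+\ell+|\Im z|)^{2s}$. Therefore $v\mapsto r^{d/2}v$ maps $\Ds$ isomorphically onto $H^s(\mathcal C)$, and $f\mapsto r^{d/2+2s}f$ maps $(\Ds)^*$ isomorphically onto $H^{-s}(\mathcal C)$.

\section{Strong unique continuation for operators of finite type}\label{s:type}

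Let $L$ have type $j$ and put $\sigma=s+j$. After an affine change of variables we may assume that $Q=|\xi|^2$ and that $u$ is a solution in $B_1$ which is flat at $0$. We assume that either $h\in L^p(B_1)$ with $p>p_0$, or $r^{2s}h\in L^\infty(B_1)$. By \eqref{type},
\begin{equation}\label{fact}
(-\Delta)^\sigma u=P(D)Lu\qquad\text{in }\R^N .
\end{equation}
The first lemma reduces antilocality to the isotropic case; a similar device appears in \cite{Lin}.

\begin{Lemma}\label{l:anti}
If $u=0$ near $0$, then $u\equiv0$.
\end{Lemma}
\begin{proof}
The equation gives $Lu=0$ near $0$. By \eqref{fact}, the distribution $v=(-\Delta)^{j+1}u\in H^{s-2j-2}(\R^N)$ satisfies $v=(-\Delta)^sv=0$ near $0$. An element of a Sobolev space with this property is zero \cite[Theorem 1.2]{GSU}. Hence $u\equiv0$.
\end{proof}

\subsection{A Carleman inequality with loss}
Set $F=r^{2s}Lu$. For $0<\rho\leq1$ write $F=F_\rho'+F''_\rho$, where $F'_\rho=r^{2s}hu\mathbf 1_{B_\rho}$. Interpolating between flatness and $u\in L^{2N/(N-2s)}$, we see that $r^{-\tau}hu\in L^{2N/(N+2s)}(B_1)$ for all $\tau$. The distribution $r^{d/2}F''_\rho$ is bounded in $H^{-s}(\mathcal C)$ uniformly in $\rho$, and it vanishes for $r<\rho$. Multiplying it by $r^{-\tau-d/2}$, cut off smoothly to $r>\rho/2$, we get
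\begin{equation}\label{outer}
\|F''_\rho\|_{\tau,-s}\leq (C/\rho)^{\tau+N}\qquad(\tau\geq1).
\end{equation}
In the same way, $r^{-\tau}F\in H^{-s}(\mathcal C)$ for all $\tau\geq-d/2$. Let $g=r^{2\sigma}P(D)(r^{-2s}F)$. Then $g=\sum_{i\leq2j}(r\partial_r)^iB_iF$, where $B_i$ is a differential operator of order at most $2j-i$ on $\Sp$ which changes the degree of a spherical harmonic by at most $2j$. Consequently
\begin{equation}\label{g}
\|g\|_{\tau,-s-2j}\leq C\|F\|_{\tau,-s}.
\end{equation}

\begin{Lemma}\label{l:mellin}
Each $\widetilde u_\ell$ is holomorphic in $\Re z>-d/2$, and
\begin{equation}\label{zeros}
\widetilde u_\ell(\ell+2\sigma+2n)=0\qquad\text{for }n=0,1,2,\dots
\end{equation}
If $\tau\in\frac12+\N$ is large and $z=\tau+it$, then
\begin{equation}\label{point}
\Lambda^s|\widetilde u_\ell(z)|\leq C\Big(\frac{\Lambda}{1+|z-\ell|}\Big)^{\sigma}\Lambda^{-s-2j}|\widetilde g_\ell(z)| .
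\end{equation}
\end{Lemma}
\begin{proof}
The weighted bounds on $u$ and $F$ show that $\widetilde u_\ell$ and $\widetilde g_\ell$ are holomorphic in the half-plane and attain their boundary values in $L^2_{\rm loc}$. By \eqref{fact}, $\mu_\ell\widetilde u_\ell=\widetilde g_\ell$ on the boundary line, hence in the half-plane. Since $\sigma$ is not an integer, $\mu_\ell$ has a pole at each point $\ell+2\sigma+2n$. This proves \eqref{zeros}.

Stirling's formula and the reflection formula give $|\Gamma(w+\sigma)/\Gamma(w)|\geq c(1+|w|)^\sigma$ whenever $w$ is at distance at least $1/4$ from the nonpositive integers. Hence $|\mu_\ell(z)|\geq c(1+|z-\ell|)^\sigma\Lambda^\sigma$, which is \eqref{point}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigid}(i)]
Here $j=0$ and $g=F$. By \eqref{point} and \eqref{outer} with $\rho=1$,
\[
\|u\|_{\tau,0}\leq C\|F\|_{\tau,-s}\leq C\tau^{-s}\|u\|_{\tau,0}+C^\tau .
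\]
So $\|u\|_{\tau,0}\leq2C^\tau$ for large $\tau\in\frac12+\N$. Thus $u=0$ near $0$, and Lemma \ref{l:anti} applies.
\end{proof}

From now on $h\in L^p(B_1)$. Put $\delta_0=2s-N/p>0$, so that $\|h\|_{L^{p_0}(B_\rho)}\leq C\rho^{\delta_0}$. From \eqref{sob}, H\"older's inequality and \eqref{outer} we obtain
\begin{equation}\label{F}
\|F\|_{\tau,-s}\leq C\rho^{\delta_0}\|u\|_{\tau,s}+(C/\rho)^{\tau+N}.
\end{equation}
Since $\Lambda\leq2\tau+2|z-\ell|$, \eqref{point} and \eqref{g} give the Carleman inequality $\|u\|_{\tau,s}\leq C\tau^\sigma\|F\|_{\tau,-s}<\infty$. We insert \eqref{F} with $\rho=c\tau^{-\sigma/\delta_0}$, $c$ small, and absorb. The result is
\begin{equation}\label{growth}
\|u\|_{\tau,0}\leq\|u\|_{\tau,s}\leq\tau^{C\tau}\qquad\text{for large }\tau\in\tfrac12+\N .
\end{equation}

\subsection{Removing the loss}
The factor $\tau^\sigma$ comes only from the region where $|z-\ell|$ is much smaller than $\tau$. We use the zeros \eqref{zeros} to show that this region can be neglected.

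\begin{proof}[Proof of Theorem \ref{t:type}]
Suppose that $u\not\equiv0$. The function $\Phi(\tau)=\log\|u\|_{\tau,0}$ is smooth and convex. By Lemma \ref{l:anti}, $u$ vanishes in no neighbourhood of $0$, so
\begin{equation}\label{super}
\Phi(\tau)/\tau\to\infty\qquad\text{as }\tau\to\infty.
\end{equation}
By \eqref{growth} and convexity, $\Phi'(\tau)\leq C_1\log\tau$ for large $\tau$. For small $\eta$ and large $T$, the interval $[\sqrt T,T]$ contains at least $c\eta^{-1}\log T$ disjoint intervals $[(1-\eta)\tau,(1+\eta)\tau]$ with $\tau\in\frac12+\N$. Hence we can fix $\eta>0$ and find arbitrarily large $\tau\in\frac12+\N$ such that
\[
\Phi'(\tau+R)-\Phi'(\tau-R)\leq\tfrac1{100},\qquad R=\eta\tau .
\]
For these $\tau$ we have $\Phi(\tau+b)\leq\Phi(\tau)+b\Phi'(\tau)+R/100$ when $|b|\leq R$. Define
\[
V_\ell(z)=e^{-\Phi(\tau)-(z-\tau)\Phi'(\tau)}\,\widetilde u_\ell(z).
\]
On each vertical line with $|\Re z-\tau|\leq R$, the $L^2$ norm of $V_\ell$ is at most $\sqrt{2\pi}\,e^{R/100}$. By the mean value inequality, $|V_\ell(z)|\leq Ce^{R/100}$ for $|\Re z-\tau|\leq R-1$.

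Let $\Re z_0=\tau$ and $|z_0-\ell|\leq R/8$. By \eqref{zeros}, for large $\tau$ the function $V_\ell$ has at least $R/20$ zeros within distance $R/4$ of $z_0$. Apply Jensen's formula to $\langle V_\ell(z),V_\ell(z_0)\rangle$ in the disc $|z-z_0|<R/2$. It gives
\[
|V_\ell(z_0)|\leq Ce^{R/100}2^{-R/20}\leq Ce^{-R/50}.
\]
Therefore the region $|z-\ell|\leq R/8$ contributes at most $C\tau^{s+1}e^{-R/50}e^{\Phi(\tau)}$ to $\|u\|_{\tau,s}$. For large $\tau$ this is less than $\frac12\|u\|_{\tau,s}$.

Outside that region, the factor in parentheses in \eqref{point} is at most $C/\eta$. By \eqref{g} and \eqref{F},
\[
\|u\|_{\tau,s}\leq C_\eta\|F\|_{\tau,-s}\leq C_\eta'\rho^{\delta_0}\|u\|_{\tau,s}+C_\eta(C/\rho)^{\tau+N}.
\]
Now $\rho$ can be fixed independently of $\tau$ so that the first term is absorbed. Thus $\Phi(\tau)\leq C\tau$ along an unbounded sequence, which contradicts \eqref{super}.
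\end{proof}

\section{Local asymptotics and genericity}\label{s:generic}

The following expansion adapts the classical argument of Bers \cite{Be}. It holds for every smooth kernel. We need to keep track of the constants.

\begin{Lemma}\label{l:exp}
Let $a\in\mathcal A$, $p>p_0$, and let $u$ be a solution in $B_1$ with $\|h\|_{L^p(B_1)}+\|u\|_{\Ds}\leq K$. Then $u$ is continuous in $B_1$, and exactly one of the following holds.
\begin{itemize}
\item[\rm(a)] $u=q+O(|x|^{k+\delta})$ as $x\to0$, with $\delta>0$ and $q\not\equiv0$ a homogeneous polynomial of degree $k$.
\item[\rm(b)] $|u(x)|\leq C_k|x|^k$ in $B_{1/2}$ for every $k$. The constant $C_k$ depends only on $k,N,s,p,K$ and $a$, and is uniform for $a$ in a compact subset of $\mathcal A$.
\end{itemize}
\end{Lemma}
\begin{proof}
By Lemma \ref{l:G}, all constants below have the stated uniformity. For $\rho\leq1$, the distribution $E=Lu-hu\mathbf 1_{B_\rho}\in(\Ds)^*$ vanishes in $B_\rho$. Hence
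\begin{equation}\label{rep}
u=G(hu\mathbf 1_{B_\rho})+w,\qquad w(x)=\langle E,(1-\chi)G(\cdot-x)\rangle,
\end{equation}
where $\chi\in C_c^\infty(B_\rho)$ equals $1$ near $x$. The test function and its $x$-derivatives belong to $\Ds$, so all derivatives of $w$ are bounded on compact subsets of $B_\rho$. By \eqref{rep} and Young's inequality, if $u\in L^b(B_\rho)$ with $b\geq2N/d$, then on a smaller ball we can lower $1/b$ by any amount less than $1/p_0-1/p$. After finitely many steps we find that $u$ is continuous and $|u|\leq C$ in $B_{1/2}$.

Fix an irrational $\delta$ with $0<\delta<\min\{1,2s-N/p\}$. Suppose that $|u|\leq C|x|^\alpha$ in $B_{1/2}$ for some $\alpha\in\delta\N$. Let $k$ be the integer part of $\alpha+\delta$ and let $f=hu\mathbf 1_{B_{1/2}}$. H\"older's inequality gives
\[
\int_{B_\rho}|f|\leq C\rho^{d+\alpha+\delta},\qquad \int_{|y|<2|x|}G(y-x)|f(y)|\,dy\leq C|x|^{\alpha+\delta}.
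\]
For $|y|<2|x|$ we use $|H_i(x,y)|\leq C|x|^i|y|^{-d-i}$. For $|y|\geq2|x|$ we use $|G(y-x)-S_k(x,y)|\leq C|x|^{k+1}|y|^{-d-k-1}$. Since $k<\alpha+\delta<k+1$, summation over dyadic annuli yields $|T_kf|\leq C|x|^{\alpha+\delta}$.

Expanding $w$ as well, we obtain a polynomial $q$ of degree at most $k$ with $|u-q|\leq C|x|^{\alpha+\delta}$ in $B_{1/4}$. If $q\not\equiv0$, the bound $|u|\leq C|x|^\alpha$ forces $q$ to be homogeneous of degree $k$, and (a) holds. Otherwise $|u|\leq C|x|^{\alpha+\delta}$ in $B_{1/2}$, and we repeat the argument. If it never stops, (b) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:generic}]
Density follows from Theorem \ref{t:type} and Lemma \ref{l:G}. Let $\mathcal F_n$ be the set of $a\in\mathcal A$ for which there are a potential $h$ and a solution $u$ in $B_1$, flat at $0$, with
\[
\|h\|_{L^{p_0+1/n}(B_1)}+\|u\|_{\Ds}\leq n,\qquad \|u\|_{L^2(B_n)}\geq1/n .
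\]
By translation and dilation, $\mathcal A\setminus\mathcal U=\bigcup_n\mathcal F_n$. We show that $\mathcal F_n$ is closed.

Let $a_i\in\mathcal F_n$ converge to $a\in\mathcal A$, with corresponding pairs $(h_i,u_i)$. Along a subsequence, $h_i\rightharpoonup h$ in $L^{p_0+1/n}(B_1)$, $u_i\rightharpoonup u$ in $\Ds$, and $u_i\to u$ in $L^b_{\rm loc}$ for all $b<2N/d$. The symbols converge uniformly on $\Sp$, and $p_0'=N/d$. So $u$ solves the limit equation, and $(h,u)$ satisfies the same two bounds. By Lemma \ref{l:exp}, $|u_i|\leq C_k|x|^k$ in $B_{1/2}$ with $C_k$ independent of $i$. Hence $u$ is flat at $0$ and $a\in\mathcal F_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:asym}]
Since $a\in\mathcal U$, alternative (a) of Lemma \ref{l:exp} holds at every point. At a zero $x_0$, choose a direction in which $q\neq0$. Near $x_0$, the function $u$ has no zeros in an open double cone around that direction with vertex $x_0$. A set with this property at each of its points is covered by countably many Lipschitz graphs \cite[Lemma 15.13]{Ma}.
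\end{proof}

\section{Critical potentials and rigidity}\label{s:critical}

In this section $a$ is analytic. Let $\mathcal S$ be the space of bounded real functions with compact support in $\R^N\setminus\{0\}$. For $f\in\mathcal S$, the function $Gf\in\Ds$ is bounded, continuous, and analytic near $0$, with Taylor polynomials $S_kf$. For a continuous function $w$ we define the \emph{cost}
\[
[f:w]=\sum_{i\in\mathbb Z}\Big(\sup_{2^i\leq|x|<2^{i+1}}|x|^{2s}\frac{|f(x)|}{|w(x)|}\Big)^{p_0}.
\]
The quotient is taken to be $0$ outside $\supp f$, and the cost is $+\infty$ if $w$ vanishes somewhere on $\supp f$. The cost controls both $\||x|^{2s}f/w\|_\infty^{p_0}$ and $\int|f/w|^{p_0}$. When finite, it is continuous under uniform perturbations of $w$ on $\supp f$. It is invariant under $(f,w)\mapsto(c\rho^{-2s}f(\cdot/\rho),cw(\cdot/\rho))$ if $c\neq0$ and $\rho$ is a power of $2$. All scaling factors below are powers of $2$.

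A resonance of order $k$ is a source $f\neq0$ for which $[f:T_kf]$ is small. Accordingly we set
\[
\varepsilon_k=\inf\big\{[f:T_kf]:f\in\mathcal S\setminus\{0\}\big\}.
\]

\subsection{From resonances to flat solutions}

\begin{Proposition}\label{p:glue}
If $\varepsilon_k\to0$, there are $h$ and $u$ as in the first sentence of Theorem \ref{t:rigid}{\rm(ii)}. If $\sum_{k\geq k_0}\varepsilon_k<\infty$ for some $k_0$, one can also take $h\in L^{p_0}(B_1)$.
\end{Proposition}
\begin{proof}
\emph{Step 1: prescribing Taylor polynomials.} The functions $\partial^\alpha G$ are linearly independent on every closed ball $B\not\ni0$. Indeed, if $q(\partial)G=0$ on $B$, analyticity shows that $q_i(\partial)G$ is supported at $0$ for each homogeneous part $q_i$ of $q$. Then $q_i/m$ is a polynomial, homogeneous of degree $i-2s$ and of parity $(-1)^i$, so it is zero. Hence there is a linear map $E_B$, from polynomials of degree at most $k$ to bounded functions supported in $B$, with $S_kE_Bq=q$.

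\emph{Step 2: removing a leading term.} Fix $k\geq2$ with $\varepsilon_k<\infty$, and let $q\neq0$ be a homogeneous polynomial of degree $k$. A \emph{move from $q$} is a function $g\in\mathcal S$ with $S_{k-1}g=0$ and finite cost $[g:q+Gg]$. Its \emph{outcome} is $q'=q+H_kg$, so that $q+Gg=q'+O(|x|^{k+1})$. We claim that
\begin{equation}\label{move}
\text{from every $q$ there is a move with outcome $0$ and cost less than $\varepsilon_k+2^{-k}$.}
\end{equation}

Write $g^\rho=\rho^{k-2s}g(\cdot/\rho)$, so that $Gg^\rho=\rho^k(Gg)(\cdot/\rho)$. If $g_1$ is a move from $q$ to $q'\neq0$ and $g_2$ is a move from $q'$ to $q''$, then $g_1+g_2^\rho$ is a move from $q$ to $q''$ for small $\rho$. Its cost tends to the sum of the two costs as $\rho\to0$.

Any two nonzero homogeneous polynomials of degree $k$ are joined by a smooth path avoiding $0$. By compactness there are $c>0$ and finitely many balls $B$ such that every polynomial on the path has modulus at least $c$ on one of them. Divide the path into $n$ equal steps. Each step $q\to q'$ is realized by a move $E_B(q'-q)$ of cost $O(n^{-p_0})$. Since $p_0>1$, the total cost is arbitrarily small. So it suffices to prove \eqref{move} for one polynomial.

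Choose $f\neq0$ with $[f:T_kf]<\varepsilon_k+2^{-k}$. The identity $G(y-ty)=(1-t)^{-d}G(y)$ gives
\begin{equation}\label{diag}
H_k(y,y)=\binom{k+d-1}{k}G(y)\geq\frac dk\,G(y)>0 .
\end{equation}
Adding to $f$, if necessary, a small multiple of the indicator of a small ball centred on $\supp f$, we may therefore assume that $q_*=-H_kf\neq0$. Take a closed ball $B$ on which $q_*$ has no zeros. Put $b=S_{k-1}f$ and
\[
f_R=R^{-2s}\big(E_B[b(R\,\cdot)]\big)(\cdot/R).
\]
Then $S_kf_R=b$. As $R\to\infty$, both $|x|^{2s}f_R$ and $Gf_R$ are $O(R^{k-1})$ uniformly, and $Gf_R=b+O(R^{-2})$ on compact sets. For $g=f-f_R$ we have $S_kg=-q_*$. On $\supp f$ the function $q_*+Gg$ tends to $T_kf$, and on $RB$ its modulus is at least $cR^k$. So for large $R$, $g$ is a move from $q_*$ to $0$ whose cost tends to $[f:T_kf]$. This proves \eqref{move}.

\emph{Step 3: iteration.} Take $k_0$ large. By Step 1 there is $f_0\in\mathcal S$, supported outside $\overline{B_1}$, such that $u_0=Gf_0$ vanishes to order exactly $k_0$ at $0$. Suppose that $u_n$ has been constructed. If its Taylor series at $0$ vanishes, we stop. Otherwise let $q$ be its leading term and $k_n$ the degree of $q$. Take $g$ from \eqref{move}, and set $g_n=g^\rho$ and $u_{n+1}=u_n+Gg_n$. Then $u_{n+1}$ vanishes to order greater than $k_n$.

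We have $|Gg^\rho|\leq C\min\{|x|,\rho\}^{k_n}$ with $C$ independent of $\rho$. So we can choose $\rho$ so small that $\supp g_n$ lies in $B_{2^{-n}}$ and misses the earlier supports, $|g_n|\leq1$, and
\[
[g_n:u_{n+1}]<\varepsilon_{k_n}+2^{-k_n},\qquad |Gg_n|\leq2^{-n}|x|^{k_n-1},\qquad
\|Gg_n\|_\infty\leq2^{-n-1}\min_{\supp g_i}|u_{i+1}|\quad(i<n).
\]
Let $u=G(f_0+\sum_n g_n)$. It is continuous, nonzero, belongs to $\Ds$, and is $O(|x|^k)$ for all $k$. Moreover $|u|\geq\frac12|u_{n+1}|$ on $\supp g_n$, so $[g_n:u]\leq2^{p_0}(\varepsilon_{k_n}+2^{-k_n})$. The potential $h=\sum_ng_n/u$ has the required properties.
\end{proof}

\subsection{Bounds in the absence of resonances}
The aim of this subsection and the next is the following.

\begin{Proposition}\label{p:rigid}
If $\varepsilon_k>k^{-2}$ for infinitely many $k$, then $L$ is of finite type.
\end{Proposition}

The first lemma turns an integral lower bound for $S_k$ into a pointwise one.

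\begin{Lemma}\label{l:convex}
Let $\Sigma\Subset\R^N\setminus\{0\}$ be open and nonempty, let $\lambda>0$, and let $J$ be the dimension of the space $\mathcal P$ of polynomials of degree at most $k$. Suppose that $\int_\Sigma|S_k(x,y)|\,dy\geq8J^3\lambda$ for all $x\in\Sigma$. Then there is $f\neq0$ with $|f|\leq\mathbf 1_\Sigma$ and $|S_kf|\geq\lambda$ on $\supp f$.
\end{Lemma}
\begin{proof}
By Step 1 above, $\|\phi\|_*=\int_\Sigma|\phi(S_k(\cdot,y))|\,dy$ is a norm on $\mathcal P^*$. Give $\mathcal P$ the dual norm. By Auerbach's lemma there are dual bases $(q_i)$ and $(\phi_i)$ consisting of unit vectors. The measure $d\mathfrak m=\sum_i|\phi_i(S_k(\cdot,y))|\,dy$ on $\Sigma$ has mass $J$.

Evaluation at $x$ is the functional $\sum_iq_i(x)\phi_i$. The hypothesis therefore gives $\max_i|q_i(x)|\geq8J^2\lambda$ on $\Sigma$. Let $q=\sum t_iq_i$, with $t_i$ independent and uniformly distributed in $[-\frac1{2J},\frac1{2J}]$. Then $\|q\|\leq\frac12$, and for each $x\in\Sigma$ the probability that $|q(x)|<\lambda$ is at most $1/(4J)$. So we can fix $q$ such that $Z=\{x\in\Sigma:|q(x)|<\lambda\}$ satisfies $\mathfrak m(Z)\leq\frac14$. In particular $q\neq0$.

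The compact convex set $\{S_kf:|f|\leq\mathbf 1_{\Sigma\setminus Z}\}$ has support function
\[
\int_{\Sigma\setminus Z}|\phi(S_k(\cdot,y))|\,dy\geq(1-\mathfrak m(Z))\|\phi\|_*\geq\tfrac34\|\phi\|_* .
\]
Hence it contains $q$, which proves the lemma.
\end{proof}

Until the end of the proof of Proposition \ref{p:rigid} we assume its hypothesis. We put $M=6N+6$. A \emph{gauge} is a smooth positive function on $\R^N\setminus\{0\}$, positively homogeneous of degree $1$. It need not be convex.

\begin{Lemma}\label{l:gauge}
There are an infinite set $\mathcal N\subset\N$ and a dense set $X\subset\Sp$ with the following property. For each $x\in X$ there are a gauge $\nu$ and unit vectors $x_n\to x$, $n\in\mathcal N$, such that for large $n$
\begin{equation}\label{star}
|H_n(x_n,y)|\leq n^M\nu(x_n)^n\nu(y)^{-n-d}\qquad\text{for all }y\neq0 .
\end{equation}
\end{Lemma}
\begin{proof}
Fix any gauge $\nu$. Let $k$ be large with $\varepsilon_k>k^{-2}$, and put $\Sigma=\{|\nu-1|<1/k\}$. There is $\bar x\in\Sigma$ with
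\[
\int_\Sigma|S_k(\bar x,y)|\,dy\leq k^{3N+3}.
\]
Otherwise Lemma \ref{l:convex} would apply with $\lambda\geq ck^3$, and since $|Gf|\leq C$ we would get $\varepsilon_k\leq Ck^{-3}$.

Let $\nu(y)=1$. The ball $B=B_{c/k}(y)$ lies in $\Sigma$. By Cauchy's estimates, $S_k(\bar x,\cdot)$ is holomorphic and bounded by $C^k$ on a complex ball of fixed radius around $y$. So it differs from its Taylor polynomial $q$ of degree $k$ at $y$ by at most $1$ in $C^1(B)$. Markov's inequality gives $\|\nabla q\|_{L^\infty(B)}\leq Ck^3\|q\|_{L^\infty(B)}$, and hence also $\|q\|_{L^\infty(B)}\leq Ck^{3N}\|q\|_{L^1(B)}$. By \eqref{tele}, $|H_{k+1}(\bar x,y)|\leq Ck^{6N+5}$. Homogeneity now gives \eqref{star} with $n=k+1$ and $x_n=\bar x/|\bar x|$.

We next choose $\nu$ so as to locate $x_n$. Let $K$ be a spherical cap. For any unit vector $x$, the function $H_n(x,\cdot)$ is bounded by $C^n$ on a fixed complex neighbourhood of $\Sp$, and $H_n(x,x)\geq c/n$ by \eqref{diag}. Apply the two constants theorem along a great circle through $x$ and the centre of $K$. It gives $\sup_K|H_n(x,\cdot)|\geq c_K^n$, with $c_K>0$ independent of $x$ and $n$. Take $\nu=1$ on $K$ and $\nu=c_K/2$ on the part of $\Sp$ outside the doubled cap. Then \eqref{star} forces $x_n$ into the doubled cap for large $n$. A diagonal argument over a countable base of caps concludes the proof.
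\end{proof}

For $x\in X$ we fix such a gauge and sequence, and set $\omega_n=\nabla\log\nu(x_n)$ and $\omega(x)=\nabla\log\nu(x)$. Note that $\omega_n\cdot x_n=\omega(x)\cdot x=1$. The bound \eqref{star} gives an approximate holomorphic extension of $G$ to a half-plane.

\begin{Lemma}\label{l:approx}
Let $x\in X$, let $e$ be a unit vector with $\omega_n\cdot e=0$, and put $g(t)=G(e+tx_n)$. For large $n\in\mathcal N$ there is a polynomial $g_n$ such that
\[
|g_n(\lambda)|\leq C_Rn^{M+1}\quad\text{if }\Re\lambda\geq0,\ |\lambda|\leq R,\qquad\quad
|g-g_n|\leq Cn^{M+1}e^{-\sqrt n}\quad\text{on }[R_1,R_1+1].
\]
Here $R$ is arbitrary, and $R_1$, $C$, $C_R$ do not depend on $n$ or $e$.
\end{Lemma}
\begin{proof}
For $t\geq2$ we have $\nu(x_n+e/t)\geq\nu(x_n)\exp(-C/t^2)$. So \eqref{star} gives
\[
|g^{(n)}(t)|\leq Cn!\,n^Mt^{-n-d}\exp(Cn/t^2).
\]
Define
\[
g_n(\lambda)=\frac{(-1)^n}{(n-1)!}\int_{\sqrt n}^\infty(t-\lambda)^{n-1}g^{(n)}(t)\,dt .
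\]
The first bound follows from $|t-\lambda|^2\leq t^2(1+R^2/n)$. Since $g^{(i)}(t)=O(t^{-d-i})$ at infinity, $g(\lambda)$ is given for real $\lambda$ by the same integral with lower limit $\lambda$. If $R_1$ is large and $R_1\leq\lambda\leq t\leq\sqrt n$, then $(1-\lambda/t)^{n-1}\exp(Cn/t^2)\leq\exp(-n/t)\leq\exp(-\sqrt n)$. This gives the second bound.
\end{proof}

\subsection{Planar sections of the fundamental solution}
Let $\Pi$ be a plane through $0$. The complex lines of $\Pi\otimes\mathbb C$ form a Riemann sphere, in which the real lines form a circle. We regard one of the two hemispheres as the hyperbolic plane $\mathbb H$. Each $o\in\mathbb H$ is a null line of a positive definite form $Q$ on $\Pi$, unique up to a factor. In suitable $Q$-orthonormal coordinates, $w=(y_1+iy_2)/(y_1-iy_2)$ maps $\mathbb H$ onto the unit disc and $o$ to $0$. The geodesic with endpoints $[x]$ and $[e]$ passes through $o$ exactly when $Q(x,e)=0$.

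The function $\gamma=GQ^{d/2}$ is even and homogeneous of degree $0$, so it is a positive analytic function on the circle $|w|=1$. We call $Q$ \emph{adapted of order $j$} if $\gamma$ is a Laurent polynomial in $w$ with exponents in $[-j,j]$. Equivalently, $GQ^{j+d/2}$ is a polynomial on $\Pi$. In that case $\gamma$ has a pole or a nonzero value at $w=0$, because its mean is positive. So the continuation of $G|_\Pi$ blows up at the null vectors of $Q$ and nowhere else. It follows that an adapted form is unique up to a factor. It also follows that its eccentricity is bounded independently of $\Pi$, since $G$ is holomorphic in a complex neighbourhood of $\Sp$.

For $x\in X\cap\Pi$, let $\Gamma_x$ be the geodesic joining $[x]$ to the line $\Pi\cap\omega(x)^\perp$.

\begin{Lemma}\label{l:plane}
Let $x,x'\in X$ span a plane $\Pi$, and assume that $\omega(x)\cdot x'\neq0$. Then $\Gamma_x$ and $\Gamma_{x'}$ cross, and the form $Q$ associated with the crossing point is adapted. Its order is bounded in terms of $N$ and a lower bound for the acute angle of crossing.
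\end{Lemma}
\begin{proof}
The two geodesics are distinct, since $[x']$ is not an endpoint of $\Gamma_x$. If they cross, let $o$ be the crossing point, and consider the four open half-planes which they bound. If not, let $o$ be any point strictly between them, and consider the two half-planes containing $o$. In both cases these half-planes cover $\mathbb H\setminus\{o\}$ and are star-shaped with respect to $w=0$. We prove that the form $Q$ associated with $o$ is adapted. The second case is then impossible, by uniqueness of adapted forms.

We make the same construction in $\Pi_n=\operatorname{span}(x_n,x_n')$, using $\omega_n$ and $\omega_n'$, with points $o_n\to o$ and forms $Q_n\to Q$. In the first case $o_n$ is the crossing point. The functions $\gamma_n=GQ_n^{d/2}$ are holomorphic on a fixed annulus $r_0<|w|<1/r_0$, where they are uniformly bounded and converge to $\gamma$. We take $r_0$ so close to $1$ that both geodesics meet $\{|w|<r_0\}$, and fix $r_1\in(r_0,1)$.

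There is $\vartheta>0$ with $2\pi/\vartheta\in\N$ such that each sector
\[
W_i=\{0<|w|\leq r_1,\ |\arg w-i\vartheta|\leq\vartheta\}
\]
lies in one of the half-planes, say $U_i$, both in the limit and for all large $n$. In the first case the geodesics are diameters, and it suffices that $2\vartheta$ be smaller than their acute angle.

Suppose that $U_i$ is bounded by the geodesic through $[x_n]$; the case of $[x_n']$ is the same. For the appropriate unit vector $e\in\Pi_n\cap\omega_n^\perp$, the points of $U_i$ are $[e+\lambda x_n]$ with $\Re\lambda>0$. With $g_n$ from Lemma \ref{l:approx}, put
\[
\gamma_{n,i}=g_n(\lambda)\,Q_n(e+\lambda x_n)^{d/2}.
\]
The power is continued from the unit circle through the simply connected set $U_i\cap\{|w|>r_0\}$, and from there to $W_i$. Then $|\gamma_{n,i}|\leq Cn^{M+1}$ on $W_i$. By Lemma \ref{l:approx} and the two constants theorem in $U_i\cap\{|w|>r_0,\ |\lambda|<R\}$, with $R$ large and fixed,
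\[
|\gamma_{n,i}-\gamma_n|\leq \exp(-c\sqrt n)\qquad\text{on }W_i\cap\{|w|=r_1\}.
\]
The sector $W_i\cap W_{i+1}$ has opening $\vartheta$. On its bisector, the harmonic measure of its outer arc is at least $c|w|^\kappa$, where $\kappa=\pi/\vartheta$. A second use of the two constants theorem gives, on the bisector,
\[
|\gamma_{n,i}-\gamma_{n,i+1}|\leq Cn^{M+1}\exp(-c\sqrt n\,|w|^\kappa).
\]

Fix an integer $l\geq1$. Cut the circle $|w|=r_1$ at the bisectors, replace $\gamma_n$ by $\gamma_{n,i}$ on the $i$-th arc, and deform that arc to the two adjacent bisectors. We obtain
\[
\Big|\oint_{|w|=r_1}\gamma_nw^{l-1}dw\Big|\leq o(1)+Cn^{M+1}\int_0^1\exp(-c\sqrt n\,t^\kappa)\,t^{l-1}dt
\leq o(1)+Cn^{M+1-l/(2\kappa)} .
\]
Letting $n\to\infty$, we see that the coefficient of $w^{-l}$ in $\gamma$ vanishes for $l>2\kappa(M+1)$. As $\gamma$ is real on the circle, so does the coefficient of $w^l$.
\end{proof}

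\begin{proof}[Proof of Proposition \ref{p:rigid}]
Apply Lemma \ref{l:plane} to pairs with $\delta\leq|x-x'|\leq2\delta$ and $\omega(x)\cdot x'\neq0$, where $\delta$ is small and fixed. The crossing angle is twice the $Q$-angle between $x$ and $x'$, so it is comparable to $\delta$ by the bound on eccentricity. Hence there is $j$ such that, for each $x\in X$, a dense set of planes $\Pi\ni x$ carries an adapted form $Q_\Pi$ of order $j$, and
\begin{equation}\label{omega}
\omega(x)\cdot y=\frac{Q_\Pi(x,y)}{Q_\Pi(x,x)}\qquad\text{for }y\in\Pi.
\end{equation}
In particular $\omega$ is bounded on $X$. Normalize the forms to have trace $1$. By compactness every plane has an adapted form of order $j$, and by uniqueness this form depends continuously on the plane. Passing to limits, we find for every $x\neq0$ a vector $\omega(x)$ which satisfies \eqref{omega} for all $\Pi\ni x$.

We claim that the forms $Q_\Pi$ are, up to factors, the restrictions of a single positive definite form $\widetilde Q$ on $\R^N$. We may assume $N\geq3$. By \eqref{omega}, the relation $\omega(x)\cdot y=0$ is symmetric in $x$ and $y$, and the map $[x]\mapsto[\omega(x)]$ is injective. By symmetry it takes collinear points to collinear points. It is also onto: if $y_1,\dots,y_{N-1}$ span a hyperplane and $x\neq0$ is orthogonal to all the $\omega(y_i)$, then $\omega(x)$ is normal to that hyperplane.

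By the fundamental theorem of projective geometry, $\omega(x)$ is parallel to $Ax$ for an invertible matrix $A$. Symmetry of the relation makes $A^Tx$ parallel to $Ax$ for all $x$, so $A^T$ is a multiple of $A$. Since $Ax\cdot x\neq0$ for $x\neq0$, the matrix $A$ is symmetric and, after a change of sign, positive definite. The form $\widetilde Q(x)=Ax\cdot x$ defines the same orthogonality as $Q_\Pi$ on each plane. This proves the claim.

Thus $G\widetilde Q^{\,j+d/2}$ is a homogeneous polynomial of degree $2j$ on every plane through $0$. It is then a polynomial of degree at most $2j$ on every affine line, and so a polynomial on $\R^N$. By Lemma \ref{l:G}, $L$ is of finite type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigid}(ii)]
If $L$ is not of finite type, then $\varepsilon_k\leq k^{-2}$ for large $k$ by Proposition \ref{p:rigid}. If $L$ has type $j\geq1$, then $\varepsilon_k\leq Ck^{-(j-s)p_0}$ for large $k$ by Proposition \ref{p:app} below. This bound tends to zero, and it is summable when $j\geq2$. Proposition \ref{p:glue} gives the conclusion.
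\end{proof}

\appendix

\section{Resonances for operators of finite type}\label{s:app}

\begin{Proposition}\label{p:app}
If $L$ has type $j\geq1$, then $\varepsilon_k\leq Ck^{-(j-s)p_0}$ for large $k$.
\end{Proposition}
\begin{proof}
A linear change of variables alters costs by a bounded factor, so let $Q=|\xi|^2$. Since $j$ is minimal, $|\xi|^2$ does not divide $P$. Hence $P$ is nonzero at some complex null vector, which after a rotation is $\zeta=e_1+ie_2$. Write $Z=x_1+ix_2=\rho e^{i\varphi}$, $\sigma=s+j$ and $\ell=k+2j$. Fix $\beta\in C_c^\infty((1,2))$ with $\beta\geq0$ and $\beta\not\equiv0$, and put
\[
f_0=\beta(|x|^2)Z^\ell,\qquad b(v)=\frac1{\Gamma(\sigma)}\int_v^\infty(t-v)^{\sigma-1}\beta(t)\,dt .
\]
The function $b$ is smooth. Since $\sigma>1$, we have $b(0)-b(v)\geq c>0$ for $v\geq1$.

\emph{Step 1: the main term.} With $n=\ell+N/2$,
\[
(-\Delta)^{-\sigma}f_0=Z^\ell\,\frac{4^{-\sigma}}{\Gamma(\sigma)}\int_0^1(1-t)^{\sigma-1}t^{n-\sigma-1}b(t|x|^2)\,dt .
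\]
This is the classical formula for Riesz potentials of radial functions in dimension $2n$, see \cite{Rub}. It can be checked by Mellin inversion, since for $\beta(v)=v^{-z}$ with $\sigma<\Re z<n$ it reduces to \eqref{mu}. The right side equals $c_\ell b_\ell(|x|^2)Z^\ell$, where $c_\ell=4^{-\sigma}\Gamma(n-\sigma)/\Gamma(n)\asymp k^{-\sigma}$, and $b_\ell(v)$ is the average of $b(tv)$ under a probability measure concentrating at $t=1$. So $b_\ell(0)=b(0)$, and $b_\ell\to b$ uniformly on $[0,2]$ with each derivative uniformly bounded.

Applying $P(D)$ we find, for $|x|^2\leq2$,
\[
Gf_0=A_k\big(b_\ell(|x|^2)Z^k+O(\rho^{k+1}/k)\big),\qquad A_k=(-1)^jc_\ell P(\zeta)\frac{\ell!}{k!},\qquad |A_k|\asymp k^{j-s}.
\]
Thus $S_kf_0=A_kb(0)Z^k$ and, uniformly for $|x|^2\leq2$,
\begin{equation}\label{main}
T_kf_0=A_k\big(b(|x|^2)-b(0)+o(1)\big)Z^k\qquad\text{as }k\to\infty.
\end{equation}

\emph{Step 2: high angular frequencies.} Let $g=\beta(|x|^2)\rho^\ell e^{il\varphi}$, where $l$ is an integer with $|l|\geq6k$. We claim that
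\begin{equation}\label{high}
|Gg|\leq C\rho^{k+1}\quad\text{in }\R^N,
\end{equation}
with $C$ independent of $k$ and $l$. If $R_\theta$ denotes rotation in the $(x_1,x_2)$-plane, then
\[
Gg(x)=\int g(y)\,\frac1{2\pi}\int_0^{2\pi}G(x-R_\theta y)e^{il\theta}d\theta\,dy .
\]
Let $\rho_x>0$ and $\rho_y$ be the values of $\rho$ at $x$ and $y$. Since $|g(y)|\leq C\rho_y^{k+1}$, the region $\rho_y\leq\rho_x$ contributes $O(\rho_x^{k+1})$.

For $\rho_y=e^\lambda\rho_x$ with $\lambda>0$, use $G=\widetilde P/|x|^{2j+d}$ and
\[
|x-R_\theta y|^2=\sum_{i\geq3}(x_i-y_i)^2+2\rho_x\rho_y\big(\cosh\lambda-\cos(\theta+\theta_0)\big),
\]
where $\theta_0$ is real. If $\theta$ is replaced by $\theta+i\eta$ with $|\eta|\leq\lambda/2$, the real part of this expression keeps at least half its value, because $\cosh\eta-1\leq\frac12(\cosh\lambda-1)$. Moreover the Hermitian norm of $x-R_{\theta+i\eta}y$ is at most
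\[
|x-R_\theta y|+\rho_y(e^{\lambda/2}-1)\leq2e^{\lambda/2}|x-R_\theta y| .
\]
We may therefore move the inner contour to $\Im\theta=\operatorname{sgn}(l)\lambda/2$, where the integrand is bounded by $Ce^{(j-3k)\lambda}|x-R_{\Re\theta}y|^{-d}$. Since $|g(y)|\leq Ce^{(k+1)\lambda}\rho_x^{k+1}$, this proves \eqref{high}. In particular $S_kg=0$.

\emph{Step 3: avoiding the nodal set.} Let $\psi$ be a smooth real $\frac\pi4$-periodic function with mean $1$ which vanishes near $\frac\pi4\mathbb Z$. Put
\[
f=\Re\big(\overline{A_k}|A_k|^{-1}f_0\big)\,\psi(k\varphi).
\]
Expand $\psi$ in its absolutely convergent Fourier series. The constant term is covered by \eqref{main}. The other terms have angular frequencies in $\ell+8k(\mathbb Z\setminus\{0\})$ and are covered by \eqref{high}. Where $f\neq0$ we have $|\cos k\varphi|\geq c$. Hence, for large $k$,
\[
|T_kf|\geq ck^{j-s}\rho^k,\qquad|f|\leq C\rho^\ell\leq C'\rho^k\qquad\text{on }\supp f .
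\]
Finally, replace $f$ by $f\mathbf 1_{\{\rho>\eta\}}$. For fixed $k$ this changes $T_kf$ by $O(\eta^\ell)=o(\eta^k)$ on $B_2$ as $\eta\to0$. So for small $\eta$ both inequalities persist, with $c/2$ in place of $c$, and $T_kf$ has no zeros on the new support. Therefore $[f:T_kf]\leq Ck^{-(j-s)p_0}$.
\end{proof}

\end{document}
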